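\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{palatino}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathfrak{s}}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\rot}{rot}

\begin{document}

\title[Stein splittings and rational balls with both orientations]{Stein splittings and symplectic rational balls\\ with both orientations}
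\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{57K43, 57K33, 32Q28}

\begin{abstract}
We show that there are infinitely many irreducible homology $3$-spheres $Y$ such that both $Y$ and $-Y$ bound contractible Stein domains in $\C^2$. This answers a question of Etnyre, Ozbagci and Tosun, who asked whether $S^3$ is the only $3$-manifold that bounds symplectic rational homology balls with both orientations. The examples come from a general decomposition theorem. Every closed oriented smooth $4$-manifold is the union of two Stein domains, glued along their boundaries, \emph{both} of which induce the given orientation. One can prescribe the spin$^c$ structure, and keep the homotopy types of any given splitting into $2$-handlebodies. In the decomposition of Akbulut and Matveyev, one of the two domains has the opposite orientation. It follows that every compact complex surface splits into two pieces, each ambiently isotopic to a Stein domain. We also show that every $2$-handlebody is homology equivalent to a $4$-manifold that is Stein with both orientations.
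\end{abstract}

\maketitle

\section{Introduction}

Whether a rational homology $3$-sphere bounds a smooth rational homology ball does not depend on its orientation. For symplectic fillings, the known results point the other way. The lens spaces that bound symplectic rational homology balls are the spaces $L(m^2,mh-1)$, see \cite{Lisca} and the account in \cite{EOT1}, and none of them remains in this family when its orientation is reversed. Etnyre, Ozbagci and Tosun \cite{EOT2} proved that one of the two orientations of a small Seifert fibered space with complementary legs is always obstructed. Alfieri, Cavallo and Matkovi\v c \cite{ACM} proved the same for Brieskorn spheres with three singular fibers. The general problem was posed as follows.

\begin{question}[Etnyre--Ozbagci--Tosun 2025, \cite{EOT2}]\label{q:EOT}
Is $S^3$ the only closed, connected, oriented $3$-manifold $Y$ for which both $Y$ and $-Y$ are symplectically filled by rational homology balls?
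\end{question}

The answer is no. It remains no if the fillings are required to be Stein, to be contractible, and to lie in $\C^2$.

\begin{theorem}\label{thm:spheres}
There are infinitely many irreducible integral homology spheres $Y$ such that each of $Y$ and $-Y$ is the oriented boundary of a contractible Stein domain in $\C^2$.
\end{theorem}

Gompf \cite{Gompf13} constructed many homology spheres that bound such a domain with one orientation. Mark and Tosun \cite{MT} found a contractible manifold whose boundary is Stein fillable with both orientations, but the manifold itself is Stein with neither.

\subsection{Stein splittings of closed $4$-manifolds}
Theorem~\ref{thm:spheres} comes from the case $X=S^4$ of a result about all closed $4$-manifolds. We call a compact oriented $4$-manifold \emph{Stein} if it has the structure of a Stein domain inducing its orientation. A \emph{$2$-handlebody} is a compact connected oriented $4$-manifold built from handles of index at most two. Every connected Stein domain is one.

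A \emph{splitting} of a closed connected oriented smooth $4$-manifold is a decomposition $X=X_+\cup_Y X_-$ into two $2$-handlebodies. Both are oriented as $X$ is, so $Y=\partial X_+=-\partial X_-$. Any handle decomposition of $X$ gives a splitting. We recall the convex decomposition theorem.

\begin{theorem}[Akbulut--Matveyev 1998, \cite{AM}]\label{thm:AM}
Given a splitting $X=X_+\cup X_-$, there is a splitting $X=X'_+\cup X'_-$, with $X'_\pm$ homotopy equivalent to $X_\pm$, such that $X'_+$ and $-X'_-$ are Stein.
\end{theorem}

Here the two Stein domains fill the same oriented $3$-manifold. The same is true in the decompositions of Baykur \cite{Baykur}, where the two contact structures agree. Our main result removes the reversal of orientation. By a \emph{map of splittings} $X'_+\cup_{Y'}X'_-\to X_+\cup_YX_-$ we mean a continuous map that sends $X'_\pm$ to $X_\pm$ and restricts to a map $Y'\to Y$ of degree one.

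\begin{theorem}\label{thm:main}
Let $X=X_+\cup_YX_-$ be a splitting and let $\s$ be a spin$^c$ structure on $X$. Then there is a splitting $X=X'_+\cup_{Y'}X'_-$ such that
\begin{enumerate}
\item both $X'_+$ and $X'_-$ are Stein, and the Stein structures induce the restrictions of $\s$, and
\item there is a map of splittings that restricts to homotopy equivalences $X'_\pm\to X_\pm$.
\end{enumerate}
\end{theorem}

Applied to the double of a $2$-handlebody $V$, the theorem gives a $3$-manifold that bounds, with each orientation, a Stein domain homotopy equivalent to $V$. So no restriction on the homotopy type of the fillings can make the answer to Question~\ref{q:EOT} positive.

When $X$ is a complex surface, Gompf \cite{Gompf13} showed that the positively oriented piece in Theorem~\ref{thm:AM} can be taken to be holomorphically embedded. We obtain this for either piece of one splitting.

\begin{corollary}\label{cor:complex}
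Every compact connected complex surface $X$ has a splitting in which each side is ambiently isotopic to a Stein domain in $X$. In particular, the splitting hypersurface can be made strictly pseudoconvex as the boundary of either side. If $X$ is simply connected, one side can be taken to be contractible.
\end{corollary}

\subsection{Manifolds that are Stein with both orientations}
The two fillings in Theorem~\ref{thm:spheres} need not be diffeomorphic. If we prescribe only the homology, a single manifold serves for both orientations.

\begin{theorem}\label{thm:both}
For every $2$-handlebody $V$ there is a $2$-handlebody $V'$ such that $V'$ and $-V'$ are both Stein, together with a map $V'\to V$ that is an isomorphism on integral homology and is onto on fundamental groups.
\end{theorem}

In particular, there are integral homology balls other than $B^4$ that are Stein with both orientations, and there are rational homology balls with this property and any given finite first homology. A reader who wants only one counterexample to Question~\ref{q:EOT} will find a short algebraic one in Example~\ref{ex:beauville}.

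We now describe the proof of Theorem~\ref{thm:main}. Akbulut and Matveyev raise Thurston--Bennequin numbers by adding positive clasps. This works on both sides at once because their two domains induce the same orientation on $Y$. In our setting a clasp that is positive for one side is negative for the other, so we need a source of twisting that does not depend on the orientation. In Section~\ref{sec:pairs} we show that crossing a Weinstein $1$-handle is such a source. In Section~\ref{sec:stable} we use $1$-handles freely and make both sides Stein, at the price of replacing $X$ by $X\#n(S^1\times S^3)$. In Section~\ref{sec:remove} we cancel the new summands by attaching the same $2$-handles to both sides. These need a large amount of twisting. It is supplied in Section~\ref{sec:twisting} by many more $1$-handles, arranged so that all of them cancel once a single loop $\mu$ is killed. The cost of killing $\mu$ is independent of $n$ and of the amount of twisting, so it can be paid at the very beginning. The remaining results are proved in Section~\ref{sec:apps}.

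\subsection{Final remarks and questions}
Our construction does not combine Theorems~\ref{thm:spheres} and~\ref{thm:both}, because $\mu$ is killed in a different way on each side. So we ask:

\begin{question}
Is there a contractible $4$-manifold other than $B^4$ that is Stein with both orientations?
\end{question}

We also do not know whether the homology spheres in Theorem~\ref{thm:spheres} can be chosen to be hyperbolic.

\section{Stein pairs and Legendrian graphs}\label{sec:pairs}

\subsection{Handles and twisting}
For a framed Legendrian knot $K$, let $\tw(K)$ be the number of right-handed turns that the contact planes make relative to the framing. Every link is $C^0$-close to a Legendrian link, and the same holds for arcs relative to their ends. We will keep links fixed and move contact structures by isotopies instead.

\begin{theorem}[Eliashberg 1990, \cite{E1}; see also \cite{CE,Gompf98,Weinstein}]\label{thm:handles}
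Let $S$ be a Stein domain, possibly disconnected. A manifold obtained from $S$ by attaching $1$-handles, or by attaching $2$-handles along a framed Legendrian link all of whose components have $\tw\geq1$, is Stein. The new contact structure is given by Weinstein's contact surgery, and agrees with the old one outside a small neighborhood of the attaching spheres.
\end{theorem}

Here each attaching circle $K$ is first stabilized $\tw(K)-1$ times, with signs of our choice. For a $2$-handle $h$ we write $\tw(h)$ and $\rot(h)$ for the invariants of its attaching circle, and $[h]\in H^2$ for the class dual to its cocore. Suppose $S$ is a $1$-handlebody, and compute rotation numbers with a complex trivialization of $TS$. Then the first Chern class of the resulting domain is $\sum\rot(h)[h]$, computed after stabilizing. Changing the sign of one stabilization of $h$ changes the spin$^c$ structure by $\pm[h]$. See \cite[Section~2]{Gompf98}.

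Let $K_1$ and $K_2$ be disjoint oriented framed Legendrian knots in $\partial S$, and attach a $1$-handle with one foot on each. The knots join to a framed Legendrian knot $K_1\#K_2$ with
\begin{equation}\label{eq:sum}
\tw(K_1\#K_2)=\tw(K_1)+\tw(K_2)+1,\qquad \rot(K_1\#K_2)=\rot(K_1)+\rot(K_2),
\end{equation}
see \cite{EH}. The $1$-handle and a $2$-handle along $K_1\#K_2$ together form a round $1$-handle, as used in \cite{EOT2}. Smoothly, attaching it is the same as gluing neighborhoods of $K_1$ and $K_2$ to each other by their framings. We also recall that finitely many circles $S^1\times\{p\}$ in $\partial(S^1\times D^3)$, with their product framings, can be made simultaneously Legendrian with $\tw=\rot=0$. This holds for either orientation of $S^1\times D^3$.

\subsection{Stein pairs}
A \emph{Stein pair} $(X_+,X_-)$ consists of two Stein domains, possibly disconnected, and an identification $\partial X_+=Y=-\partial X_-$. Thus $Y$ carries a positive contact structure $\xi_+$ and a negative contact structure $\xi_-$. Both are cooriented, and each may be isotoped independently of the other. In cylindrical coordinates on $\R^3$ set
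\[
\alpha_\pm=r^2d\theta\pm dz.
\]

\begin{definition}
An embedded graph in $Y$, possibly with components that are knots, is \emph{Legendrian for the pair} if it is tangent to both $\xi_+$ and $\xi_-$ and each vertex is the origin of a given chart of the following kind. The edges are rays $\{z=0,\ \theta=\mathrm{const}\}$, and as cooriented plane fields $\xi_+=\ker\alpha_+$ and $\xi_-=\ker(\epsilon\alpha_-)$. We call $\epsilon=\pm1$ the \emph{sign} of the vertex, and the values of $\theta$ on the rays its \emph{angles}.

If $e$ is an edge or a knot in such a graph, $\tau(e)\in\frac12\Z$ is the number of right-handed turns that $\xi_+$ makes relative to $\xi_-$ along $e$.
\end{definition}

For a knot $K$ with any framing we have
\[
\tau(K)=\tw_+(K)+\tw_-(K),
\]
where $\tw_\pm$ is computed in $(\pm Y,\xi_\pm)$. Changing the framing moves twisting from one summand to the other. Hence, \emph{if $\tau(K)\geq2$, then $K$ has a framing with which Theorem~\ref{thm:handles} applies on both sides.}

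The next lemma extends \eqref{eq:sum} to pairs and to vertices of any valence.

\begin{lemma}\label{lem:neck}
Let $v$ and $v'$ be two vertices of a graph that is Legendrian for a Stein pair, and suppose they have the same sign and the same angles. Attach a $1$-handle at $\{v,v'\}$ to both $X_+$ and $X_-$. The result is a Stein pair. It has a Legendrian graph obtained by deleting $v$ and $v'$ and joining rays of equal angle across the handle. For each resulting edge or knot, $\tau$ is the sum of the values of $\tau$ on the old edges it contains, plus the number of times it crosses the handle.
\end{lemma}

\begin{proof}
On $\R^4$ with coordinates $(r,\theta,p,q)$ consider the Liouville forms
\[
\Lambda_\pm=r^2d\theta\pm(q\,dp+2p\,dq).
\]
They induce opposite orientations and have the same Liouville vector field $\frac12r\partial_r+2p\partial_p-q\partial_q$. On each of the hyperplanes $q=1$ and $q=-1$ they restrict to $\alpha_\pm$, where $z=qp$. Identify the charts at $v$ and $v'$ with neighborhoods of the origins of these hyperplanes. Weinstein's surgery replaces the two balls $r^2+p^2\leq\eta^2$ by a hypersurface $T\cong S^2\times[0,1]$ that is transverse to the Liouville field, misses the $q$-axis, and is invariant under the orthogonal group of $(r,\theta,p)$-space. We use the same $T$ on both sides, with the form $\Lambda_+$ for $X_+$ and $\epsilon\Lambda_-$ for $X_-$. This gives a Stein pair. Both forms vanish on the half-planes $\{p=0,\ \theta=\mathrm{const}\}$, which cut $T$ in the required arcs.

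Orient one of these arcs, and let $\kappa\in\R/\pi\Z$ be the right-handed angle about it from the surface $\{p=0\}$ to $\xi_+$. The reflection $p\mapsto-p$ exchanges the two plane fields, so the angle from $\xi_-$ to $\xi_+$ is $2\kappa$. From the formula for $\alpha_+$, we have $\kappa=\arctan r$ on a ray directed towards its vertex and $\kappa=-\arctan r$ on a ray directed away from it. So $\kappa$ changed by $-2\arctan\eta$ along the two deleted segments. On the annulus $T\cap\{p=0\}$ the form $\Lambda_+$ restricts to $r^2d\theta$, which is nowhere zero. Thus $\kappa$ does not vanish along the new arc, and it must run from $\arctan\eta$ to $\pi-\arctan\eta$. The two changes differ by $\pi$, so $2\kappa$ gains one full turn.
\end{proof}

We call this operation the \emph{vertex sum} at $v$ and $v'$.

\section{Stein splittings after adding copies of $S^1\times S^3$}\label{sec:stable}

A \emph{diagram} for a splitting is a description of each $X_\pm$ as a Stein $1$-handlebody $H_\pm$ with $2$-handles attached along a framed Legendrian link. We impose no condition on the twisting, so every splitting has a diagram. By general position we always take the belt circles of the two sides to be disjoint in $Y$. A link in $Y$ that misses them can be regarded as a link in $\partial H_+$ and also as a link in $\partial H_-$. Belt circles are framed by their cocores.

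The goal of this section is the following result. Note that a spin$^c$ structure on $X$ determines one on $X\#n(S^1\times S^3)$, which we denote by the same letter.

\begin{proposition}\label{prop:stable}
Let $X=X_+\cup_YX_-$ be a splitting and $\s$ a spin$^c$ structure on $X$. There are a splitting $X^1=X^1_+\cup_{Y^1}X^1_-$, a map of splittings $f\colon X^1\to X$, and knots $\delta,t_1,\dots,t_n$ in $Y^1$ with the following properties.
\begin{enumerate}
\item $X^1=X\#n(S^1\times S^3)$, and $t_j$ is freely homotopic to the circle factor of the $j$th summand.
\item The loops $f(\delta)$ and $f(t_j)$ are null-homotopic in $Y$. The map $f$ induces isomorphisms
\[
\pi_1(X^1_\pm)/\langle\!\langle t_1,\dots,t_n\rangle\!\rangle\to\pi_1(X_\pm)\quad\text{and}\quad H^2(X_\pm)\to H^2(X^1_\pm),
\]
and $\chi(X^1_\pm)=\chi(X_\pm)-n$.
\item The knot $\delta$ is null-homotopic in $X^1_+$ and in $X^1_-$.
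\item $(X^1_+,X^1_-)$ is a Stein pair for which $\delta$ is Legendrian with $\tau(\delta)=0$. Both Stein structures induce $\s$.
\end{enumerate}
\end{proposition}

\subsection{Two model splittings}
Let $H$ be a $1$-handlebody, and let $A\cup B\subset\partial H$ be a link each of whose two components is a $0$-framed unknot. Let $H_A$ be obtained from $H$ by removing a neighborhood of a boundary-parallel disk bounded by $A$ and attaching a $2$-handle along $B$. In Kirby's notation, $A$ is dotted. Define $H_B$ symmetrically. Both manifolds are bounded by the surgery on $A\cup B$, and
\begin{equation}\label{eq:double}
H_A\cup-H_B\cong H\cup-H.
\end{equation}
To see this, start from the double of $H$. Take the disk bounded by $A$ in the first half and the disk bounded by $B$ in the second, and reassign a neighborhood of each disk to the opposite half.

For the first model, let $H=B^4$ and let $B$ be the Mazur pattern in the solid torus $S^3\setminus A$. This pattern has winding number one and is unknotted in $S^3$. It has a Legendrian representative in $J^1(S^1)$ with Thurston--Bennequin number $2$; see \cite[Section~2]{AM} or \cite[proof of Theorem~3.1]{CFHH}. We get a splitting
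\[
S^4=W_+\cup W_-,\qquad W_+=H_A,\quad W_-=-H_B,
\]
into contractible manifolds, with a diagram in which the $2$-handle of $W_+$ has $\tw=2$. Let $\delta_0$ be a $0$-framed meridian of $A$. On the positive side it is a longitude of a solid torus containing $B$, so we may take it to be the $1$-jet of a large constant, and $\tw_+(\delta_0)=0$. On the negative side it is a small meridian of the attaching circle, which we realize with $\tw_-(\delta_0)=-1$.

The sides of the second model are examples of the protocorks of Ladu \cite{Ladu}.

\begin{lemma}\label{lem:plumbing}
For each $k\geq1$ there is a splitting $P=P_+\cup P_-$ of $\#^{2k}(S^1\times S^3)$, with a diagram and with loops $t_1,\dots,t_{2k}\subset\partial P_+$ that represent the circle factors and miss the belt circles, such that the following hold.
\begin{enumerate}
\item Each $P_\pm$ consists of a $1$-handlebody $G_\pm$ with $2k+1$ one-handles, and a single $2$-handle with $\tw=2k$ and $\rot=0$.
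\item The group $\pi_1(G_\pm)/\langle\!\langle t_1,\dots,t_{2k}\rangle\!\rangle$ is infinite cyclic, generated by the attaching circle.
\item The belt circle $a$ of $P_-$ is Legendrian in $\partial G_+$ with $\tw(a)=\rot(a)=0$. Up to sign, it is homologous in $G_+$ to the attaching circle.
\end{enumerate}
\end{lemma}

\begin{proof}
Plumb two copies of $S^2\times D^2$, with zero sections $S_A$ and $S_B$, at points $p_0,\dots,p_{2k}$ whose signs add up to one. In each sphere join $p_0$ to every other $p_j$ by arcs that are disjoint except at $p_0$. The arcs form a wedge of $2k$ circles. Let $H$ be a regular neighborhood of this wedge. Each sphere meets $H$ in a boundary-parallel disk, so the plumbing is $H$ with $2$-handles attached along two $0$-framed unknots $A$ and $B$. Surgery on $S_A$ gives $H_A$ and surgery on $S_B$ gives $H_B$. Set $P_+=H_A$ and $P_-=-H_B$. By \eqref{eq:double} this is a splitting of $\#^{2k}(S^1\times S^3)$. Let $t_j$ be a loop in the boundary of the plumbing that runs over the $j$th arc of $S_A$ and returns over the $j$th arc of $S_B$.

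Let $\Pi_B$ be $S_B$ with small disks about the $p_j$ removed. Since $P_+$ is obtained by surgery on $S_A$,
\[
P_+=(D^3\times S^1)\cup(\Pi_B\times D^2),
\]
where $\partial\Pi_B$ is attached to the circles $\{p_j\}\times S^1$ with their product framings. The arcs in $\Pi_B$ give $2k$ one-handles, and we let $G_+$ be their union with $D^3\times S^1$. The rest of $\Pi_B$ is a disk. It gives a $2$-handle attached along the connected sum of the $2k+1$ circles, oriented according to the signs of the $p_j$. Make these circles Legendrian with $\tw=\rot=0$. Then (1) follows from \eqref{eq:sum}.

The attaching circle is homologous to $\pm S^1$, since the signs add up to one. The loop $t_j$ crosses the $j$th of the new $1$-handles once and otherwise lies in $D^3\times S^1$. This gives (2). The same description applies to $P_-$. The cocore of its $2$-handle is a fiber $\{p\}\times D^2$ over a point $p\in S_A$. So $a$ is one more circle $\{p\}\times S^1$ in $\partial D^3\times S^1$ with the product framing, which gives (3).
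\end{proof}

\subsection{Splicing}
The next operation is a version of the move in \cite{AM}, with $P$ in place of the contractible pieces used there. By symmetry it applies equally to a $2$-handle of $X_-$.

\begin{lemma}\label{lem:splice}
Let $X=X_+\cup_YX_-$ be a splitting with a diagram, let $L\subset Y$ be a link missing the belt circles, and let $h$ be a $2$-handle of $X_+$. For all large $k$ there are a splitting $\widehat X$ of $X\#P$, a diagram for it, and a map of splittings $f\colon\widehat X\to X$ with the following properties.
\begin{enumerate}
\item The new $1$-handlebodies are $H_\pm\natural G_\pm$, and there is one new $2$-handle $h_\pm$ on each side, with $\tw(h_+)=2k$, $\rot(h_+)=0$ and $\tw(h_-)\geq1$. The number $\tw(h)$ increases by one and $\rot(h)$ is unchanged. Nothing changes near $L$ or near the other attaching circles, and $f$ is the identity on $L$.
\item The loops $f(t_j)$ are null-homotopic in $Y$. The map $f$ identifies $\pi_1(\widehat X_\pm)/\langle\!\langle t_1,\dots,t_{2k}\rangle\!\rangle$ with $\pi_1(X_\pm)$, and $\chi(\widehat X_\pm)=\chi(X_\pm)-2k$.
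\item The maps $f^*\colon H^2(X_\pm)\to H^2(\widehat X_\pm)$ are isomorphisms that preserve the classes of the old $2$-handles. Moreover $[h_+]=\pm[h]$ and $[h_-]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ and $m$ be the attaching and belt circles of $h$. Let $h'$ be the $2$-handle of $P_-$, with attaching circle $K'$ and belt circle $a$. Form $X\#P$ by removing the interiors of the $4$-balls $h$ and $h'$, each a copy of $D^2\times D^2$. Glue their boundaries by exchanging the two factors, composed with a reflection of one factor if the orientations require it. Then $X\#P$ is the union of
\[
\widehat X_+=(X_+\setminus h)\cup_{\nu(K)=\nu(a)}P_+\qquad\text{and}\qquad\widehat X_-=X_-\cup_{\nu(m)=\nu(K')}G_-,
\]
where $\nu$ denotes a solid torus neighborhood and both gluings respect the framings.

Each gluing is a round $1$-handle. So on the positive side $h$ is now attached along $K\#a$, and $h_+$ is the $2$-handle of $P_+$. On the negative side $h_-$ is attached along $m\#K'$. Before choosing $k$, make $m$ Legendrian in $\partial H_-$ by an isotopy supported near $m$. By \eqref{eq:sum},
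\[
\tw(K\#a)=\tw(K)+1,\qquad\tw(m\#K')=\tw(m)+2k+1.
\]
The second number is positive for large $k$. This gives the diagram in (1).

Define $f$ to be the identity on $X\setminus h$. By Lemma~\ref{lem:plumbing}(2), and since a solid torus is aspherical, there is a retraction $G_-\to\nu(K')=\nu(m)\subset Y$ that sends every $t_j$ to a null-homotopic loop. Use it to define $f$ on $G_-$. At this point $f$ maps $\partial P_+$ to $\partial h$, and it extends to a map $P_+\to h$ because $h$ is contractible. This is a map of splittings.

Modulo the $t_j$, the group $\pi_1(P_+)$ is trivial and $\pi_1(G_-)$ is freely generated by $K'$. Also $\chi(P_+)=1-2k$ and $\chi(G_-)=-2k$. So (2) follows from van Kampen's theorem.

Finally consider the handle cochain complexes, using Lemma~\ref{lem:plumbing}(2) and (3). On the positive side we have added a generator $[h_+]$ to the presentation of $H^2$, and the new $1$-handles impose only the relation $[h_+]=\pm[h]$. On the negative side we have added a generator $[h_-]$ and the relation $[h_-]=0$. The map $f$ is the identity over the cocores of the old handles other than $h$, and it induces an isomorphism $H^2(h,\nu(K))\to H^2(P_+,\nu(a))$. This gives (3).
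\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Take two copies of $S^4=W_+\cup W_-$ and form their connected sum at points of the two copies of $\delta_0$. The result is a splitting of $S^4$ with sides $W_\pm\natural W_\pm$. By \eqref{eq:sum}, the knot $\delta=\delta_0\#\delta_0$ has $\tw_+(\delta)=1$ and $\tw_-(\delta)=-1$. Choose a diagram for $X$, and sum $X$ with this $S^4$ along balls bisected by the splitting hypersurfaces and disjoint from $\delta$. The new sides are $X_\pm\natural W_\pm\natural W_\pm$. Mapping the punctured $S^4$ to the deleted ball, each side to the corresponding half, gives a map of splittings that is a homotopy equivalence on each side.

Now apply Lemma~\ref{lem:splice} repeatedly to $2$-handles with $\tw\leq0$. At each step let $L$ consist of $\delta$ and all the loops $t_j$ introduced so far. A step raises the twisting of one such handle and creates no new ones, so after finitely many steps every $2$-handle has $\tw\geq1$. By Theorem~\ref{thm:handles} we then have a Stein pair, and $\delta$ is Legendrian for it with $\tau(\delta)=0$. Properties (1) and (2) follow by composing the maps from the lemma. The two $2$-handles of $W_+\natural W_+$ have $\tw=2$ and are never spliced. So this contractible manifold remains a subhandlebody of the positive side, and it contains $\delta$. On the negative side $\delta$ is already null-homotopic in the $1$-handlebody. This gives (3).

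It remains to adjust the spin$^c$ structures. In a last round, splice once more at each $2$-handle that comes from the original diagram of $X$. This preserves everything proved so far. We treat the positive side; the negative side is the same. Identify its second cohomology with $H^2(X_+)$ by $f^*$. This group is generated by the classes of the original handles $h_1,\dots,h_l$ of $X_+$. In the last round $h_i$ acquires a companion $h_{i,+}$, with $[h_{i,+}]=\pm[h_i]$, twisting $2k_i$ and rotation number $0$. After stabilizing, its rotation number can be any odd integer of absolute value less than $2k_i$.

Let $J$ be the Stein structure for which these rotation numbers all equal $1$ and every other handle is stabilized positively. The other handles created on this side in the last round have class zero. So $c_1(J)\in H^2(X_+)$ does not depend on the choices made in that round. Neither does the restriction of $c_1(\s)$, since $f$ only collapses the added summands into balls. The difference $\Delta\in H^2(X_+)$ between $\s$ and the spin$^c$ structure of $J$ satisfies $2\Delta=c_1(\s)-c_1(J)$. Hence $\Delta$ lies in a finite set that is known before the last round. Choose $M$ so that every element of this set is a combination of the $[h_i]$ with coefficients at most $M$ in absolute value, and take all $k_i>M+1$. Changing the signs of stabilizations of the $h_{i,+}$ then gives a Stein structure inducing $\s$.
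\end{proof}

\section{Removing the copies of $S^1\times S^3$}\label{sec:remove}

This section contains the proof of Theorem~\ref{thm:main}. It rests on the following result, which allows us to kill any number of loops on both sides of a Stein pair once a single knot $\delta$ is available.

\begin{proposition}\label{prop:kill}
Let $(X_+,X_-)$ be a Stein pair with connected boundary $Y$. Let $\delta$ be a knot that is Legendrian for the pair with $\tau(\delta)\geq0$, and let $t_1,\dots,t_n$ be any loops in $Y$. Then there is a cobordism $C$ starting at $Y$, made of $d$ one-handles and $d+n$ two-handles for some $d$, such that the Stein structures extend, after deformation, to $X_+\cup C$ and $X_-\cup-C$.

Moreover, let $x_1,\dots,x_d$ be the free generators that the $1$-handles add to $\pi_1(Y)$. Up to conjugation and inversion, the attaching circles $c_1,\dots,c_{d+n}$ satisfy
\begin{enumerate}
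\item $c_1=x_1\delta$, and $x_1$ has exponent sum zero in every other $c_i$,
\item $c_i=x_i$ modulo $x_1,\dots,x_{i-1}$, for $2\leq i\leq d$, and
\item $c_{d+j}=t_j$ modulo $x_1,\dots,x_d$, for $1\leq j\leq n$.
\end{enumerate}
\end{proposition}

We postpone the proof to Section~\ref{sec:twisting}. We also need a standard fact.

\begin{lemma}\label{lem:he}
Let $f\colon(V',\partial V')\to(V,\partial V)$ be a degree one map of $2$-handlebodies that induces an isomorphism of fundamental groups. If $\chi(V')=\chi(V)$, then $f\colon V'\to V$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Let $\pi=\pi_1(V)$. A degree one map is onto in homology with coefficients in $\Z\pi$ \cite[Lemma~2.2]{Wall}. Both spaces are homotopy equivalent to finite $2$-complexes. So the algebraic mapping cone of $f$ is a finite free $\Z\pi$-complex $C_3\to C_2\to C_1\to C_0$ whose only homology is a module $N$ in degree $3$. It follows that $N\oplus C_2\oplus C_0\cong C_3\oplus C_1$. The free modules $C_2\oplus C_0$ and $C_3\oplus C_1$ have the same rank because the Euler characteristics agree. By a theorem of Kaplansky, see \cite{Montgomery}, a surjective endomorphism of a finitely generated free $\Z\pi$-module is injective. Thus $N=0$, and Whitehead's theorem applies.
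\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $X^1$, $f$, $\delta$ and $t_1,\dots,t_n$ from Proposition~\ref{prop:stable} and apply Proposition~\ref{prop:kill}. We obtain Stein domains
\[
X'_+=X^1_+\cup C,\qquad X'_-=X^1_-\cup-C,
\]
which together form a splitting $X'=X'_+\cup_{Y'}X'_-$.

We first identify $X'$ with $X$. Attach $n$ five-dimensional $1$-handles to $X\times[0,1]$ to reach $X^1$. Then attach $C\times[-1,1]$ along a bicollar $Y^1\times[-1,1]$. The result is a cobordism $U$ from $X$ to $X'$, with $n+d$ one-handles and with $2$-handles attached along $c_1,\dots,c_{d+n}$. Since $\delta$ is null-homotopic in $X^1$, the circle $c_1$ is homotopic to a circle that crosses the $1$-handle of $x_1$ once and crosses no other. Homotopic circles in a $4$-manifold are isotopic, so these two handles cancel, whatever the framing. In the same way $c_2,\dots,c_d$ cancel the $1$-handles of $x_2,\dots,x_d$ in turn. Then $c_{d+1},\dots,c_{d+n}$ cancel the first $n$ one-handles, by Proposition~\ref{prop:stable}(1). Hence $U$ is a product, and we use it to identify $X'$ with $X$.

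The loops $f(\delta)$ and $f(t_j)$ are null-homotopic in $Y$. So $f\colon Y^1\to Y$ extends to a map $C\to Y$ that sends every $x_i$ to the trivial element. Its restriction to $Y'$ has degree one, as $Y'$ and $Y^1$ are homologous in $C$. Using this extension on both copies of $C$ gives a map of splittings $X'\to X$. Since $\delta$ is null-homotopic on each side, the relations in Proposition~\ref{prop:kill} give
\[
\pi_1(X'_\pm)=\pi_1(X^1_\pm)/\langle\!\langle t_1,\dots,t_n\rangle\!\rangle\cong\pi_1(X_\pm).
\]
Also $\chi(X'_\pm)=\chi(X^1_\pm)+n=\chi(X_\pm)$. By Lemma~\ref{lem:he} the maps $X'_\pm\to X_\pm$ are homotopy equivalences.

Finally, $\s$ extends uniquely over $U$. The extension restricts on $X^1_\pm\subset X'_\pm$ to the spin$^c$ structure of the Stein structure, by Proposition~\ref{prop:stable}(4). Restriction $H^2(X'_\pm)\to H^2(X^1_\pm)$ is an isomorphism, since $f^*$ identifies both groups with $H^2(X_\pm)$. So the Stein structure on $X'_\pm$ induces $\s$.
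\end{proof}

\section{Producing large twisting on both sides}\label{sec:twisting}

In this section we prove Proposition~\ref{prop:kill}. We construct one Legendrian graph in $Y$ and another in the boundary of a $1$-handlebody $\Sigma\times D^2$. Four vertex sums will turn them into the attaching link.

\subsection{The graph in $Y$}
Choose a point $w'\in\delta$. For each of $\xi_+$ and $\xi_-$ there is an orientation-preserving chart at $w'$ in which the oriented knot $\delta$ is the line formed by the rays of angles $\pi$ and $0$, and in which the contact structure is defined by $\alpha_+$, respectively $-\alpha_-$. By the uniqueness of tubular neighborhoods, the two charts agree near $w'$ after an isotopy of $\xi_-$ that preserves $\delta$. This does not change $\tau(\delta)$. We regard $w'$ as a vertex of sign $-1$, and give it a third ray, of angle $\pi/2$.

In the same way, create a vertex $v'$ of sign $+1$ away from $\delta$, with $2n+1$ rays. Join the third ray of $w'$ to a ray of $v'$ by an edge $y_0$. Join the other rays of $v'$ in pairs to form loops $y_1,\dots,y_n$, with $y_j$ freely homotopic to $t_j$. After isotopies of $\xi_+$ and $\xi_-$ that are fixed near $\delta$ and the vertices, this graph is Legendrian for the pair. We have no control over the numbers $\tau(y_j)$. Fix an integer $N\geq1$ such that
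\begin{equation}\label{eq:N}
\tau(y_j)+N\geq\tfrac12\qquad\text{for }0\leq j\leq n.
\end{equation}

\subsection{Three graphs on a surface}
We first define an abstract graph $\Gamma_{\pi/2}$ with vertices $v$, $s$ and $s'$. Take oriented intervals $I_0,\dots,I_n$ and an oriented circle $I_*$. Cut each interval at $N$ points and the circle at three points. At every cut, attach the incoming end to $s$ and the outgoing end to $s'$, except that at one of the cuts of $I_*$ the roles of $s$ and $s'$ are exchanged. Give the two ends at a cut the same angle, using different angles for different cuts. Attach the two ends of $I_j$, for $j\geq1$, and the initial end of $I_0$ to $v$, at the angles that the ends of $y_j$ and of $y_0$ have at $v'$. The last segment of $I_0$ starts at $s'$ and has a free end.

Thicken this graph to an oriented surface with a Liouville form $\lambda_{\pi/2}$, as follows. Take a disk with the form $r^2d\theta$ for each vertex. For each edge other than the last segment of $I_0$, attach a two-dimensional Weinstein $1$-handle at the prescribed angles. Such an edge consists of two radii and the core of a handle, so $\lambda_{\pi/2}$ pulls back to zero on it. The last segment of $I_0$ is a radius of the disk about $s'$, ending at a boundary point $w$. Attach further $1$-handles, away from $w$, until the boundary is connected. Call the result $\Sigma$, and let $g$ be its genus.

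The same construction gives a Liouville form $\lambda_0$ on $\Sigma$ adapted to a second graph $\Gamma_0$. This graph has one vertex $u$, loops $a_1,b_1,\dots,a_g,b_g$ at $u$, and a radius $e$ from $u$ to $w$. We choose the loops so that, based at $w$ by means of $e$, they form a free basis of $\pi_1(\Sigma,w)$ in which the boundary is $\prod a_ib_ia_i^{-1}b_i^{-1}$. After scaling $\lambda_0$ and choosing the identification with $\Sigma$ suitably, $\lambda_0=\lambda_{\pi/2}$ near $\partial\Sigma$.

The automorphism
\begin{equation}\label{eq:phi}
a_i\mapsto b_i^{-1},\qquad b_i\mapsto b_ia_i
\end{equation}
fixes each commutator $a_ib_ia_i^{-1}b_i^{-1}$. It is induced by a diffeomorphism $\phi$ of $\Sigma$ that is the identity near the boundary, namely the monodromy of a connected sum of $g$ trefoils. Let $\lambda_\pi=\phi_*\lambda_0$ and $\Gamma_\pi=\phi(\Gamma_0)$. The vertex of $\Gamma_\pi$ is $u'=\phi(u)$, with polar coordinates carried over from $u$ by $\phi$.

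Let $H=\Sigma\times D^2$, and let $\varphi$ be the angle in $D^2$. The boundary of $H$ is an open book with pages $\{\varphi=\mathrm{const}\}$ and trivial monodromy. For $\varphi=0,\pi/2,\pi$, place $\Gamma_\varphi$ on the page of angle $\varphi$. The three graphs meet only at the point $w$ of the binding. Let $\Gamma$ be their union.

\begin{lemma}\label{lem:pages}
There are Stein structures on $H$ and $-H$ such that $\Gamma$ is Legendrian for the pair $(H,-H)$. The vertices $u,u',s,s',v$ have sign $+1$ and the angles chosen above. The vertex $w$ has sign $-1$ and angles $0,\pi/2,\pi$. The three edges at $w$ have $\tau\geq-\frac12$, and all other edges have $\tau=0$.
\end{lemma}

\begin{proof}
We use the construction of Thurston and Winkelnkemper \cite{TW}. By convexity, the three forms extend to a smooth loop $\lambda_\varphi$ of Liouville forms. We take it independent of $\varphi$ near $\partial\Sigma$, and locally constant near $\varphi=0,\pi/2,\pi$. For large $R$ the forms
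\[
\beta_\pm=\lambda_\varphi\pm R\,d\varphi
\]
are positive and negative contact forms on $\Sigma\times S^1$. Let $\vartheta$ be the coordinate on $\partial\Sigma$ with $d\vartheta=\lambda_0|_{\partial\Sigma}$. Extend the forms over $\partial\Sigma\times D^2$ by
\[
\beta_\pm=f_1(r)\,d\vartheta\pm f_2(r)\,d\varphi,
\]
where $f_1$, $f_2$ and $f_1f_2'-f_1'f_2$ are positive for $r>0$, and $(f_1,f_2)$ is a positive constant multiple of $(1,r^2)$ near $r=0$. The kernels $\xi_\pm$ are supported by the trivial open books of $\partial H$ and $\partial(-H)$. So, after isotopies, they are induced by the standard Stein structures on these $1$-handlebodies.

The edges ending at $w$ continue radially to the binding, and both forms vanish along every edge. At a vertex inside a page, $\beta_\pm=\alpha_\pm$ with $z=R\varphi$ up to translation. At $w$, in the coordinates $(r,\theta,z)=(r,\varphi,\vartheta)$, the forms $\beta_\pm$ are positive multiples of $\pm\alpha_\pm$. This gives the signs and the angles.

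Along an edge that does not end at $w$, both plane fields are transverse to $\partial_\varphi$, and they agree at the two ends. So $\tau=0$. Along the interior of an edge ending at $w$, the forms $\beta_+$ and $\beta_-$ are linearly independent. So the planes are distinct there, and they make at most half a turn relative to each other.
\end{proof}

\subsection{The attaching link}

\begin{proof}[Proof of Proposition~\ref{prop:kill}]
Start from the Stein pair $(X_+\sqcup H,\,X_-\sqcup-H)$ with the two graphs constructed above. Perform vertex sums at
\[
\{w,w'\},\qquad\{u,u'\},\qquad\{s,s'\},\qquad\{v,v'\}.
\]
We refer to the four $1$-handles as the $w$-, $u$-, $s$- and $v$-handles. No vertices remain, so we obtain a Legendrian link for the new pair.

The $w$-handle cancels the $0$-handle of $H$. What we have added to $Y\times[0,1]$ therefore amounts to $d=2g+3$ one-handles. We base loops at $w$ and order the new free generators $x_1,\dots,x_d$ as
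\[
\mu,\quad a_1,\dots,a_g,\quad b_1,\dots,b_g,\quad\sigma,\quad\zeta.
\]
Here $\mu$ follows $e$ to $u$, crosses the $u$-handle, and returns along $\phi(e)$. The loop $\sigma$ crosses the $s$-handle once, from $s$ to $s'$, and otherwise lies in $H$. The loop $\zeta$ follows $y_0$, crosses the $v$-handle, and returns in $H$. After sliding the feet of the handles along these loops, the $x_i$ are the generators given by the $1$-handles.

The table lists the components of the link. The values of $\tau$ come from Lemmas~\ref{lem:neck} and~\ref{lem:pages}. In the last three rows, the words are given modulo the $a_i$ and $b_i$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l|l}
\text{made from}&\text{handles crossed}&\tau&\text{word}\\ \hline
\delta,\ e,\ \phi(e)&w\text{ twice},\ u\text{ once}&\geq\tau(\delta)-1+3&\mu\delta\\
b_i,\ \phi(b_i)&u\text{ twice}&2&b_i\,\mu\,\phi(b_i)^{-1}\mu^{-1}\\
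a_i,\ \phi(a_i)&u\text{ twice}&2&a_i\,\mu\,\phi(a_i)^{-1}\mu^{-1}\\
I_*&s\text{ three times}&3&\sigma\sigma\sigma^{-1}\\
y_0,\ I_0&w,\ v\text{ once},\ s\ N\text{ times}&\geq\tau(y_0)-\frac12+N+2&\zeta\sigma^N\\
y_j,\ I_j\ (j\geq1)&v\text{ twice},\ s\ N\text{ times}&\tau(y_j)+N+2&y_j\,\zeta\sigma^{\pm N}\zeta^{-1}
\end{array}
\]
In the first row $\delta$ is suitably oriented, and in the last row $y_j$ is based by means of $y_0$. There are $d+n$ components. By \eqref{eq:N} and the assumption $\tau(\delta)\geq0$, each has $\tau\geq2$. So each has a framing with $\tw_+\geq1$ and $\tw_-\geq1$. Attach $2$-handles with these framings, and let $C$ be the resulting cobordism. By Theorem~\ref{thm:handles}, $X_+\cup C$ and $X_-\cup-C$ are Stein.

Number the components in the order of the table. Only those in the first three rows cross the $u$-handle, and (1) follows. By \eqref{eq:phi}, modulo $\mu$ the second row becomes $b_ia_i^{-1}b_i^{-1}$, which is conjugate to $a_i^{-1}$. Modulo $\mu$ and $a_i$ the third row becomes $b_i$. The fourth row is $\sigma$, and modulo $\sigma$ the fifth is $\zeta$. This proves (2), and the last row gives (3).
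\end{proof}

\begin{remark}
The $u$-handle, together with the $2$-handles in the second and third rows, glues two pages of $\partial H$ to each other by $\phi$. This is a Liouville connected sum in the sense of Avdek \cite{Avdek}, performed for both orientations at once. It turns $H$ into the product of an interval with the exterior of a fibered knot whose meridian is $\mu$. The genus of the knot grows with $n$ and $N$, but the estimate in the first row does not involve it.
\end{remark}

\section{Homology spheres, complex surfaces and homology balls}\label{sec:apps}

We use the following theorem of Gompf \cite[Theorem~2.1 and Corollary~3.1]{Gompf13}. Suppose a Stein domain $V$ is smoothly embedded in a complex surface, and the complex structure it inherits is homotopic to its own through almost complex structures. Then $V$ is ambiently isotopic to a Stein domain in the surface. On a $2$-handlebody the hypothesis says that the orientations and spin$^c$ structures agree. For contractible $V$ only the orientation matters.

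\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
By Casson and Harer \cite{CH}, infinitely many Brieskorn spheres $Y_0$ bound contractible manifolds with one $1$-handle and one $2$-handle. These $Y_0$ are aspherical, and the double of each such manifold is $S^4$. Theorem~\ref{thm:main} gives a splitting $S^4=X'_+\cup_{Y'}X'_-$ into contractible Stein domains and a degree one map $Y'\to Y_0$.

Since $\pi_2(Y_0)=0$, this map factors up to homotopy through the wedge of the prime summands of $Y'$. So some summand $Y$ maps to $Y_0$ with nonzero degree. It is an irreducible homology sphere. By Eliashberg \cite{E2}, see also \cite[Theorem~16.7]{CE}, a Stein domain whose boundary is a connected sum is diffeomorphic to the corresponding boundary connected sum of Stein domains. Thus $\pm Y$ bounds a contractible Stein domain that embeds in $X'_\pm$, and hence in $\C^2$, preserving orientation. By Gompf's theorem both embeddings are isotopic to ones with Stein image.

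A closed orientable $3$-manifold admits maps of nonzero degree to only finitely many homology spheres \cite{BRW}. Therefore, as $Y_0$ varies, infinitely many different $Y$ occur.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:complex}]
Apply Theorem~\ref{thm:main} to any splitting of $X$, with $\s$ the spin$^c$ structure of the complex structure. Then apply Gompf's theorem to each side. If $X$ is simply connected, start from a splitting with one contractible side, as in \cite[Section~4]{AM}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:both}]
Write $V$ as a $1$-handlebody $H_0$ with $2$-handles attached along $t_1,\dots,t_{n-1}$. Let $H_1=H_0\natural(S^1\times D^3)$, and let $\delta=S^1\times\{p\}$ in the boundary of the last summand. Then $(H_1,-H_1)$ is a Stein pair for which $\delta$ is Legendrian with $\tau(\delta)=0$. Apply Proposition~\ref{prop:kill} to the loops $t_1,\dots,t_{n-1}$ and $t_n=\delta$, and set $V'=H_1\cup C$. Both $V'$ and $-V'$ are Stein.

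Collapse the $1$-handles of $\delta$ and of $x_1,\dots,x_d$. For $j<n$ the circle $c_{d+j}$ becomes homotopic in $H_0$ to $t_j$, and the other attaching circles become null-homotopic. So the collapse extends to a map $V'\to V$ that is onto on $\pi_1$ and on handle chain complexes. The kernel of the chain map is generated by $\delta,x_1,\dots,x_d$ in degree one and by $c_1,\dots,c_d,c_{d+n}$ in degree two. By Proposition~\ref{prop:kill}(1) and (2), the boundaries of $c_2,\dots,c_d$ form a basis of the span of $x_2,\dots,x_d$. Modulo this span, the boundaries of $c_1$ and $c_{d+n}$ are $\pm(x_1+\delta)$ and $\pm\delta$. So the kernel is acyclic, and the map is an isomorphism on homology.
\end{proof}

We close with an example that is independent of the rest of the paper. It is an affine version of a construction of Beauville \cite{Beauville}.

\begin{example}\label{ex:beauville}
Let $F=\{x^3+y^3=1\}\subset\C^2$, a torus with three punctures. The group $G=(\Z/3)^2$ acts by multiplying the coordinates by cube roots of unity, and $F/G\cong\C$. The elements with fixed points are those of the form $(i,0)$ or $(0,j)$. Let $(i,j)$ act on $F\times F$ as $(i,j)$ on the first factor and as $(i+j,i-j)$ on the second. This action is free.

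The squared norm on $F\times F\subset\C^4$ is invariant. It is strictly plurisubharmonic for the product complex structure, and also for the structure obtained by conjugating the second factor. These two structures induce opposite orientations. So the quotient $V$ of a large sublevel set is Stein with both orientations. We have $\chi(V)=(-3)^2/9=1$, and $H^1(V;\Q)=0$ because $H^1(F;\Q)^G=0$. Hence $V$ is a rational homology ball. Its boundary is not $S^3$, since $\pi_1(\partial V)$ maps onto $\pi_1(V)$ and therefore onto $G$.
\end{example}

\end{document}
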